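\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{df}{Definition}[section]
\newtheorem{prop}[df]{Proposition}
\newtheorem{thm}[df]{Theorem}
\newtheorem{lem}[df]{Lemma}
\newtheorem{rmk}[df]{Remark}
\newtheorem{expl}[df]{Example}
\newtheorem{thrm}{Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}

\title{\textbf{From gravitational instantons to anticanonical cycles}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Yau's compactification conjecture for complete Calabi--Yau surfaces, in their given complex structure: such a surface is quasi-projective if and only if its second Betti number is finite. We also determine exactly which complements of anticanonical cycles in rational surfaces carry a complete Calabi--Yau metric.
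\end{abstract}

\section*{Introduction}

This article is concerned with the complex surfaces that can carry a complete Calabi--Yau metric. We first recall the metrics and the algebraic surfaces involved.

\paragraph{Basic material.}
\begin{df}
A complete Calabi--Yau surface is a connected non-compact complex surface $X$ with a complete K\"ahler metric $\omega$ and a holomorphic $2$-form $\Omega$ such that $2\omega^2=\Omega\wedge\overline\Omega$.
\end{df}

Every simply connected, non-compact, complete Ricci-flat K\"ahler surface is of this kind. The triple $(\omega,\re\Omega,\im\Omega)$ is hyperk\"ahler, so the metric is K\"ahler for a $2$-sphere of complex structures. Passing from one of them to another is called a \emph{hyperk\"ahler rotation}. When the curvature is square integrable, $X$ is a \emph{gravitational instanton}. The non-flat ones come in six types \cite{SZ}: ALE and ALF, with volume growth $r^4$ and $r^3$; ALG and ALG$^*$, with growth $r^2$; ALH$^*$, with growth $r^{4/3}$; and ALH, with linear growth.

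Auvray \cite{Au} obtains ALF metrics on the minimal resolutions of the dihedral singularities by gluing a model potential at infinity and solving a Monge--Amp\`ere equation. His construction, like those of Tian--Yau \cite{TY} and Hein \cite{He}, starts from an algebraic surface. Two questions lie behind all of them. The first is whether anything is lost by starting there: Yau \cite{Ya} conjectured that complete Ricci-flat K\"ahler manifolds can be compactified complex analytically. The examples of \cite{AKL} show that some topological finiteness has to be assumed. The second question is which algebraic surfaces occur.

Our answers involve the following objects. An \emph{anticanonical cycle} is a singular nodal curve $D\in|-K_Y|$ in a smooth projective rational surface $Y$. It is a cycle of rational curves. Blowing up nodes does not change $Y\setminus D$, so we may write $D=D_1+\dots+D_n$ with $n\geq3$ and indices modulo $n$. Choose vectors $v_i\in\Z^2$, $i\in\Z$, with
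\begin{equation}\label{fan}
\det(v_i,v_{i+1})=1,\qquad v_{i-1}+(D_i^2)\,v_i+v_{i+1}=0 .
\end{equation}
The \emph{monodromy} of $D$ is the matrix $M\in SL_2(\Z)$ such that $Mv_i=v_{i+n}$. Blowing up a node inserts $v_i+v_{i+1}$ in the sequence and leaves $M$ unchanged.

\begin{df}\label{adm}
The cycle $D$ is admissible if it is of one of the following kinds:
\begin{itemize}
\item[(a)] $M$ has finite order;
\item[(b)] $\tr M=-2$, $M\neq-1$, and $\det(v,Mv)\leq0$ for all $v\in\R^2$;
\item[(c)] the matrix $(D_i\cdot D_j)$ is negative semi-definite and degenerate.
\end{itemize}
\end{df}

\begin{expl}\label{nodal}
Start from an irreducible nodal $D$ with $D^2=k$. Blowing up the node gives two components of squares $-1$ and $k-4$, whence $\tr M=2-k$. The cycle is of kind (c) for $k=0$ and of kind (a) for $k=1,2,3$. For $k=4$ one finds $M(1,0)=(-1,1)$ in a suitable oriented basis, so (b) fails. Thus $D$ is admissible exactly when $0\leq k\leq3$.
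\end{expl}

\paragraph{Results.}
Our first theorem is Yau's conjecture for Calabi--Yau surfaces. No rotation of the complex structure is allowed in it.

\begin{thrm}\label{A}
A complete Calabi--Yau surface $X$ is biholomorphic to the complement of a divisor in a smooth projective surface if and only if $b_2(X)<\infty$.
\end{thrm}

Known results, recalled in Theorem \ref{known}, reduce this statement to instantons of types ALG, ALG$^*$ and ALH$^*$. In the first two types, two opposite complex structures $\pm I_0$ are elliptic and are already understood. We treat all the other cases at once.

\begin{thrm}\label{B}
Let $X$ be a non-flat gravitational instanton of type ALG, ALG$^*$ or ALH$^*$, and let $I$ be any complex structure of its hyperk\"ahler family. In the first two cases assume $I\neq\pm I_0$. Then $(X,I)$ is biholomorphic to the complement of an anticanonical cycle $D$ in a rational surface, and the parallel holomorphic $2$-form has simple poles along $D$. The cycle is of kind (a), (b) or (c) respectively.
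\end{thrm}

The third theorem shows that this description is exact.

\begin{thrm}\label{C}
Let $D$ be an anticanonical cycle in a rational surface $Y$. Then $Y\setminus D$ carries a complete Calabi--Yau metric if and only if $D$ is admissible.
\end{thrm}

For instance, the complement of a smooth anticanonical curve in a del Pezzo surface always carries such a metric \cite{TY}. By Example \ref{nodal}, the complement of an irreducible nodal one does so only in degrees $1$, $2$ and $3$.

\paragraph{Organization of the article.}
In part \ref{models} we write down holomorphic coordinates on the three model ends, and identify these ends with punctured neighbourhoods of cycles of rational curves. Part \ref{appl} proves Theorems \ref{A} and \ref{B}, using a general extension theorem for complex structures, Theorem \ref{ext}. Part \ref{exist} proves Theorem \ref{C}. The extension theorem is proved in part \ref{proofext}.

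\medskip

Let us now place these results among earlier ones. Ozuch \cite{Oz} proved that a complete Ricci-flat $4$-manifold with finite $b_2$ has square integrable curvature. Sun and Zhang \cite{SZ} classified the ends of gravitational instantons. Together with \cite{CC1,CC3,CV,CJL,HSVZ}, their work gives a compactification for \emph{one} well-chosen complex structure. All complex structures were known to be compactifiable in type ALE \cite{Kr}, in type ALF \cite{Mi,CC2}, and, by recent work of Chen and Wei \cite{CW}, in type ALH. For those ALG spaces that are known to be Hitchin moduli spaces (see \cite{Cao}), the same conclusion follows from non-abelian Hodge theory. To our knowledge the remaining cases were open.

The difficulty is that a generic complex structure has to be compactified by functions of exponential growth, while ALG and ALG$^*$ metrics approach their models only at a polynomial rate. Theorem \ref{ext} shows that any polynomial rate suffices. Compactifying by correcting approximately holomorphic functions is an idea we take from \cite{HHN}, where the convergence is exponential. The coordinates of section \ref{coord} are the semi-flat coordinates of \cite{GMN}. The vectors \eqref{fan} form the tropicalization of \cite{GHK}, whose monodromy is studied in \cite{Ma}.

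The existence half of Theorem \ref{C} follows the gluing scheme of \cite{Au} and ends with Hein's Calabi--Yau theorem. It overlaps with the metrics known on character varieties \cite{BB} and on rational elliptic surfaces \cite{He}. In kind (c) it places no condition on the normal bundle of $D$. One instance of the obstruction, for metrics with square integrable curvature, was noticed in \cite[\S7]{SZ}.

Finally, Theorem \ref{A} requires a parallel holomorphic volume form. We do not treat non-simply connected Ricci-flat K\"ahler surfaces whose canonical bundle has non-trivial holonomy.

\section{Semi-flat ends and toric germs}\label{models}

\subsection{Holomorphic coordinates on the model ends}\label{coord}

Let $F$ be a holomorphic function of $a=a_1+ia_2$ with $V:=\re F'>0$, and let $\theta=(\theta_1,\theta_2)\in\R^2/2\pi\Z^2$. The metric
\begin{equation}\label{sf}
g=V\big(|da|^2+d\theta_1^2\big)+V^{-1}\big(d\theta_2-\im F'\,d\theta_1\big)^2
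\end{equation}
is hyperk\"ahler. For one of its complex structures, which we call $I_0$, the K\"ahler form and the holomorphic $2$-form are
\[
\omega_0=V\,da_1\wedge da_2-d\theta_1\wedge d\theta_2,\qquad
\Omega_0=da\wedge(d\theta_2+iF'd\theta_1).
\]
Set $Z=(a,-iF(a))$. A \emph{model end} is the quotient of \eqref{sf} by a transformation
\[
\gamma:\ (Z,\theta)\longmapsto (MZ+Z^0,\ M\theta+\theta^0),\qquad M\in SL_2(\Z),
\]
of one of the following types, where $\nu$ is a positive integer.
\begin{itemize}
\item[$\bullet$] \emph{ALG.} Here $F=\kappa a$ with $\re\kappa>0$, $\gamma(a)=e^{i\Theta}a$ with $\Theta>0$, and $M\neq1$ has finite order.
\item[$\bullet$] \emph{ALG$^*$.} Here $F=\frac{\nu}{\Theta}(a\log a-a)+\kappa a$ with $\kappa\in\C$, $\gamma(a)=e^{i\Theta}a$ with $\Theta$ a positive odd multiple of $\pi$, and
$M=\left(\begin{smallmatrix}-1&0\\-\nu&-1\end{smallmatrix}\right)$.
\item[$\bullet$] \emph{ALH$^*$.} Here $F=\frac{\nu}{2p}a^2$ with $p>0$, $\gamma(a)=a+ip$, and
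$M=\left(\begin{smallmatrix}1&0\\ \nu&1\end{smallmatrix}\right)$.
\end{itemize}
In the first two types, $a$ ranges over the universal cover of $\{|a|\gg1\}$ and $Z^0=\theta^0=0$. In the third, $a_1\gg1$ and $\theta^0$ is arbitrary. The distance $r$ to a fixed compact set is comparable to $|a|V^{1/2}$ in the first two types and to $a_1^{3/2}$ in the third.

\begin{rmk}\label{choice}
The ALH$^*$ model is the Gibbons--Hawking space with linear potential over $T^2\times\R_+$. The flat torus has coordinates $(a_2,\theta_1)$, and $I_0$ is the complex structure attached to the direction of $\theta_1$. After rescaling the metric, any primitive vector of the lattice of $T^2$ can serve as this direction. In this type we may therefore always arrange that a given complex structure differs from $\pm I_0$.
\end{rmk}

Set $\T=\C^2/2\pi i\Z^2$. For $\zeta=|\zeta|e^{i\alpha}\in\C^*$, define the $\T$-valued function
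\[
\eta=\frac{Z}{2\zeta}+i\theta+\frac{\zeta\overline Z}{2}.
\]
Its real part is
\begin{equation}\label{x}
x:=\re\eta=\tfrac12\big(|\zeta|+|\zeta|^{-1}\big)\big(\re(e^{-i\alpha}a),\ \im(e^{-i\alpha}F)\big).
\end{equation}

\begin{lem}\label{twistor}
Every complex structure of the model other than $\pm I_0$ has $\eta$ as local holomorphic coordinates, for some $\zeta\in\C^*$. Call it $I_\zeta$. Its parallel holomorphic $2$-forms are the multiples of $d\eta_1\wedge d\eta_2$. Moreover $-I_\zeta=I_{-1/\bar\zeta}$, and $\eta\circ\gamma=M\eta+c$ for some $c\in\C^2$.
\end{lem}

\begin{proof}
Since $dZ_1\wedge dZ_2=0$, expanding gives
\[
d\eta_1\wedge d\eta_2=\tfrac i2\,\zeta^{-1}\Omega_0+\omega_0+\tfrac i2\,\zeta\,\overline{\Omega}_0 .
\]
Up to scale, these are all the parallel self-dual forms of square zero other than $\Omega_0$ and $\overline\Omega_0$. The last two assertions are read from the definition of $\eta$.
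\end{proof}

\subsection{Toric germs}

A \emph{periodic fan} is a sequence $(v_i)_{i\in\Z}$ in $\Z^2$ with $\det(v_i,v_{i+1})=1$ and $v_{i+n}=Mv_i$, for some $M\in SL_2(\Z)$ and $n\geq3$. Write $v_{i-1}+v_{i+1}=b_iv_i$, and let $\tau_i$ be the closed cone spanned by $v_i$ and $v_{i+1}$. We think of the $\tau_i$ as lying side by side in the universal cover of $\R^2\setminus\{0\}$.

For each $i$, identify a copy of $\T$ with $(\C^*)^2$ by
\[
\eta=-v_i\log s_i-v_{i+1}\log t_i ,
\]
and add the axes $D_i=\{s_i=0\}$ and $D_{i+1}=\{t_i=0\}$. Glue consecutive copies along a neighbourhood of their common axis by the identity of $\T$, that is, by
\begin{equation}\label{mono}
s_i=t_{i+1}^{-1},\qquad t_i=s_{i+1}t_{i+1}^{\,b_{i+1}} .
\end{equation}
The result is a germ of surface along an infinite chain of rational curves, with $D_i^2=-b_i$. For $c\in\C^2$, the map $\gamma:\eta\mapsto M\eta+c$ sends chart $i$ to chart $i+n$. The quotient is a germ $N_c$ along a cycle $D$, which we call a \emph{toric germ}. We denote its complex structure by $J_0$. Translating $\eta$ shows that $N_c$ depends only on $c$ modulo the image of $1-M$.

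Put $x=\re\eta$ and $\rho=|x|$, and for $S\subset\R^2$ let $\T(S)=\{x\in S\}\subset\T$. The $i$-th \emph{sector} is $\T(C_i\cap\{\rho>R\})$, where $C_i$ is a slightly larger open cone containing $\tau_i\setminus\{0\}$ and $R$ is large. Any $n$ consecutive sectors cover a punctured neighbourhood of $D$, and approaching $D$ means $\rho\to\infty$.

Tensors on a sector are measured in the flat coordinates $(\re\eta,\im\eta)$. We write $T=O'(\rho^{-\eps})$ if $\partial^jT=O(\rho^{-j-\eps})$ for all $j\geq0$. We call $T$ \emph{exponentially small} if all its derivatives are $O(e^{-\delta\rho})$ for some $\delta>0$.

\subsection{Comparison of the two descriptions}

Consider a model end, and a periodic fan with the same matrix $M$. We say that the fan is \emph{adapted} to the model if:
\begin{itemize}
\item[$\bullet$] in types ALG and ALG$^*$, the shift $v_i\mapsto v_{i+n}$ is the lift of $M$ with angle $\Theta$. This angle is measured in the coordinate $a$ in type ALG, and on the direction $(0,1)$ in type ALG$^*$;
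\item[$\bullet$] in type ALH$^*$, all the $v_i$ lie in the half-plane $x_1>0$.
\end{itemize}
Adapted fans exist: subdivide the angle between a rational direction and its image into unimodular cones.

\begin{prop}\label{compare}
Fix a model end, an adapted fan and $\zeta\in\C^*$, with $|\alpha|\leq\pi/2$ in type ALH$^*$. Then $\eta$ identifies a neighbourhood of infinity, endowed with $I_\zeta$, with a punctured neighbourhood of $D$ in $N_c$. Suppose that a tensor $T$ satisfies, for some $\eps>0$ and all $j\geq0$,
\begin{equation}\label{decay}
|\nabla^jT|_g=O(r^{-j-\eps})\ \ \text{(ALG, ALG$^*$)},\qquad
|\nabla^jT|_g=O(e^{-\eps a_1})\ \ \text{(ALH$^*$)}.
\end{equation}
Then $T=O'(\rho^{-\eps/2})$. In the other direction, an exponentially small tensor and all its covariant derivatives decay faster than any power of $r$.
\end{prop}

\begin{proof}
The map $\eta$ sends each torus $\{a=\mathrm{const}\}$ diffeomorphically onto a torus $\{x=\mathrm{const}\}$. So we have to study the map $a\mapsto x$ of \eqref{x}. We drop the constant factor in that formula; the Jacobian is then $V$.

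In type ALG the map is linear and the metric has constant coefficients, so everything is clear.

In type ALG$^*$, replacing $(a,F)$ by $e^{-i\alpha}(a,F)$ only changes $\kappa$, so we may take $\alpha=0$. Then $x_1=a_1$, and $x_2$ is an increasing unbounded function of $a_2$, because $\partial x_2/\partial a_2=V$. Hence, outside bounded sets, each half-plane $\pm a_1\geq0$ of the universal cover maps homeomorphically onto the corresponding half-plane $\pm x_1\geq0$. This gives the identification. On a sector, $\arg a$ is bounded and $C^{-1}|a|\leq\rho\leq C|a|\log|a|$. Up to powers of $\log\rho$, the $j$-th derivatives of $(a,\theta)\mapsto\eta$ and of its inverse are $O(\rho^{1-j})$ for $j\geq1$, and those of the coefficients of $g^{\pm1}$ are $O(\rho^{-j})$ for $j\geq0$. Converting estimates from one description to the other thus costs only powers of $\log\rho$.

In type ALH$^*$, write $a=e^{i\alpha/2}(\xi_1+i\xi_2)$. Then
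\[
x=\Big(\xi_1\cos\tfrac\alpha2+\xi_2\sin\tfrac\alpha2,\ \ \tfrac{\nu}{p}\,\xi_1\xi_2\Big),
\]
and $\gamma$ adds $p\cos\frac\alpha2>0$ to $\xi_2$. So a half-strip, with $\xi_2$ bounded and $\xi_1\gg1$, is a fundamental domain for the end. On any such half-strip the map $a\mapsto x$ is injective, and
\[
\frac{x_2}{x_1}=\frac{\nu\,\xi_2}{p\cos(\alpha/2)}+O(\xi_1^{-1}).
\]
Half-strips therefore correspond to sectors of the half-plane $x_1>0$, which gives the identification. On a sector, $\rho$, $\xi_1$ and $a_1$ are comparable. All the derivatives considered in the previous case are now bounded by powers of $\rho$, and such losses do not affect exponential decay.
\end{proof}

For part \ref{exist} we also need a K\"ahler potential. Our convention is $dd^c=2i\partial\dbar$.

\begin{lem}\label{pot}
Let $\zeta=e^{i\alpha}$ be as in Proposition \ref{compare}. The K\"ahler form of $(g,I_\zeta)$ is $\omega_{\rm mod}=dd^cK$, where $K$ is a function of $x$ with
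\[
\nabla K=\big(\re(e^{-i\alpha}F),\ \im(e^{-i\alpha}a)\big).
\]
One has $2\omega_{\rm mod}^2=d\eta_1\wedge d\eta_2\wedge d\bar\eta_1\wedge d\bar\eta_2$, and $K/\rho\to+\infty$ in every sector. The function $K\circ\gamma-K$ is affine in $x$. In type ALH$^*$, its derivative in $x_2$ is $p\cos\alpha$, and $c_1=p\sin\alpha+i\theta^0_1$.
\end{lem}

\begin{proof}
Here $\eta=x+i\theta$. Replacing $(a,F)$ by $e^{-i\alpha}(a,F)$ does not change \eqref{sf}, so we compute with $\alpha=0$. The form $\re F\,dx_1+a_2\,dx_2$ is closed, which defines $K$, and
\[
\sum K_{jk}\,dx_jdx_k=V|da|^2=V\,dx_1^2+V^{-1}(dx_2-\im F'\,dx_1)^2 .
\]
Hence $g=\sum K_{jk}(dx_jdx_k+d\theta_jd\theta_k)$ and $\det(K_{jk})=1$. This proves the first two claims. As $\gamma$ is affine and preserves $g$, the function $K\circ\gamma-K$ is affine.

For any $\alpha$ we have $\langle\nabla K,x\rangle=\re(\bar aF)$. On a sector this is comparable to $V|a|^2$, whereas $\rho\leq CV|a|$. So the radial derivative of $K$ tends to $+\infty$. In type ALH$^*$, $\gamma$ preserves $\partial/\partial x_2$ and adds $ipe^{-i\alpha}=p\sin\alpha+ip\cos\alpha$ to $e^{-i\alpha}a$. The last two formulas follow.
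\end{proof}

\section{Application to gravitational instantons}\label{appl}

\subsection{Description of the program}

We start from the following known facts.

\begin{thm}\label{known}
Let $X$ be a non-flat complete Calabi--Yau surface with $b_2(X)<\infty$.
\begin{enumerate}
\item The curvature of $X$ is square integrable \cite{Oz}, and $X$ is of type ALE, ALF, ALG, ALG$^*$, ALH or ALH$^*$ \cite[Theorem 1.2]{SZ}.
\item In types ALG, ALG$^*$ and ALH$^*$, after scaling and rotating the hyperk\"ahler triple, there is a diffeomorphism from a model end of the same type onto the complement of a compact set in $X$, under which the difference of the two triples satisfies \eqref{decay}. See \cite{SZ}, and also \cite{CC1,CC3,CV,HSVZ}.
\item In types ALG and ALG$^*$, $(X,I_0)$ is the complement of a fibre in a rational elliptic surface \cite{CC1,CC3,CV}. In type ALH$^*$, $X$ is diffeomorphic to the complement of a smooth anticanonical curve in a weak del Pezzo surface \cite{HSVZ,CJL}.
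\item In each complex structure of its family, $X$ is the minimal resolution of an affine surface in types ALE \cite{Kr} and ALF \cite{Mi,CC2}. In type ALH it is the complement of an anticanonical elliptic curve in a rational surface \cite[Theorem B]{CW}.
\end{enumerate}
\end{thm}

In point 3, the components of the removed curve are linearly independent in the homology of a simply connected surface. Therefore
\begin{equation}\label{b1}
b_1(X)=0\quad\text{in types ALG, ALG$^*$ and ALH$^*$.}
\end{equation}

To prove Theorem \ref{B}, we proceed as follows:
\begin{enumerate}
\item view the complex structure on the end of $X$ as a perturbation of that of a toric germ;
\item extend this complex structure across a cycle of rational curves;
\item identify the resulting compact surface.
\end{enumerate}
Proposition \ref{compare} takes care of the first point. The second is the object of the next statement, whose proof is given in part \ref{proofext}.

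\begin{thm}\label{ext}
Let $(N_c,D)$ be a toric germ. On a punctured neighbourhood of $D$, let $J$ be an integrable complex structure and $\Omega$ a $J$-holomorphic $2$-form such that, for some $\eps>0$,
\[
J-J_0=O'(\rho^{-\eps}),\qquad \Omega-d\eta_1\wedge d\eta_2=O'(\rho^{-\eps}).
\]
Then there is a smooth complex surface $N'$ containing a cycle of rational curves $D'$, with the same self-intersection numbers as $D$, and a biholomorphism from a punctured neighbourhood of $D$, endowed with $J$, onto a punctured neighbourhood of $D'$. Under this map, approaching $D$ corresponds to approaching $D'$, and $\Omega$ extends meromorphically with divisor $-D'$.
\end{thm}

\subsection{Conclusion of the program}

\begin{proof}[Proof of Theorem \ref{B}]
By point 2 of Theorem \ref{known}, $I$ is asymptotic to a complex structure of the model. By hypothesis, or by Remark \ref{choice} in type ALH$^*$, this structure is one of the $I_\zeta$. The statements for $I$ and $-I$ are equivalent under complex conjugation, so we may assume $|\alpha|\leq\pi/2$.

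Choose an adapted fan. By Proposition \ref{compare}, the structure $I$ and a suitable multiple $\Omega$ of its parallel holomorphic $2$-form satisfy the hypotheses of Theorem \ref{ext}. Gluing $N'$ to $X$ gives a compact complex surface $Y=X\cup D$, where $D$ is now a cycle of rational curves and $K_Y=-D$.

The map $H_1(X)\to H_1(Y)$ is onto, so $b_1(Y)=0$ by \eqref{b1}. In particular $Y$ is K\"ahler. Since $K_Y=-D$, all its plurigenera vanish. Thus $Y$ is projective, and it is rational by Castelnuovo's criterion \cite{BHPV}.

The monodromy of $D$ is the matrix $M$ of the model. In type ALG it has finite order. In type ALG$^*$ we have $\det(v,Mv)=-\nu\,x_1(v)^2$. In type ALH$^*$, the divisor $\sum x_1(v_i)D_i$ has positive coefficients, and it is orthogonal to every $D_j$ by \eqref{fan}. So $D$ is of kind (c), by Zariski's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The complement of a divisor in a projective surface has finite Betti numbers. Conversely, let $b_2(X)<\infty$. If $X$ is not flat, every case is covered by Theorem \ref{B} or by points 3 and 4 of Theorem \ref{known}.

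If $X$ is flat, it is the quotient of $\C^2$ by a subgroup $\Lambda$ of $SU(2)\ltimes\C^2$ acting freely. A non-trivial element of $SU(2)$ does not have the eigenvalue $1$, so $\Lambda$ consists of translations. Its rank is at most $3$. In rank at most $2$, $X$ is $\C^2$, $\C\times\C^*$, $(\C^*)^2$, or the product of $\C$ with an elliptic curve. In rank $3$, let $H$ be the real span of $\Lambda$, and pick a primitive $\lambda\in\Lambda$ outside $iH$. The projection $\C^2\to\C^2/\C\lambda$ then makes $X$ a principal $\C^*$-bundle over an elliptic curve. All these surfaces are quasi-projective.
\end{proof}

\begin{rmk}
Theorem \ref{B} applies in particular to the Tian--Yau metrics. The complement of a smooth cubic in $\mathbb{P}^2$ is therefore also biholomorphic to the complement of an anticanonical cycle. Biholomorphisms of this kind are known from the Riemann--Hilbert correspondence for $q$-Painlev\'e equations \cite{JR}.
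\end{rmk}

\section{Metrics on the complement of a cycle}\label{exist}

In this part, $D$ is an anticanonical cycle in a rational surface $Y$, and $(v_i)$ is its fan \eqref{fan}. We set $U=Y\setminus D$, and let $\Omega$ be a $2$-form with divisor $-D$. Sections \ref{approx} to \ref{solve} construct the metric when $D$ is admissible and $M\neq1$. Section \ref{obstr} treats the case $M=1$ and the converse.

\subsection{Approximating the cycle by a toric germ}\label{approx}

Fix an ample line bundle $L$ on $Y$, with a Hermitian metric of positive curvature.

\begin{lem}\label{germ}
There are $c\in\C^2$ and a diffeomorphism between neighbourhoods of the cycles in $Y$ and in $N_c$ such that, if $J$ is the complex structure of $Y$ and $\Omega$ is suitably scaled, $J-J_0$ and $\Omega-d\eta_1\wedge d\eta_2$ are exponentially small.

Moreover, there are a K\"ahler form $\omega_Y$ on $Y$ and a function $\Lambda$ on the cyclic cover of the punctured neighbourhood with the following properties:
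\begin{itemize}
\item[$\bullet$] $dd^c\Lambda-\omega_Y$ is exponentially small, and $\Lambda=O(\rho)$ on each sector;
\item[$\bullet$] $\Lambda\circ\gamma-\Lambda$ is an affine function $\ell$ of $x$, whose linear part is
$\sum_{j=1}^n(L\cdot D_j)\det(v_j,x)$ modulo the forms $m\circ(M-1)$, $m$ linear.
\end{itemize}
\end{lem}

\begin{proof}
Let $A_i$ be the curve $D_i\cup D_{i+1}$ with its two outer nodes removed. It consists of two affine lines meeting at a point, so algebraic line bundles on it are trivial. It has a Stein neighbourhood \cite{Si}. Hence every line bundle on $Y$ has a holomorphic frame near $A_i$ that is algebraic along $A_i$.

Take such frames $s_i$, $t_i$ and $e_i$ of $\mathcal O(-D_i)$, $\mathcal O(-D_{i+1})$ and $L$. Then $(s_i,t_i)$ are coordinates near compact subsets of $A_i$. On $D_{i+1}$, the ratio of two frames coming from consecutive charts is a monomial, determined by the degree of the bundle. So, near compact subsets of $D_{i+1}$ minus its nodes, the relations \eqref{mono} and
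\[
e_i=t_{i+1}^{\,L\cdot D_{i+1}}e_{i+1}
\]
hold up to factors of the form $\mathrm{const}\cdot(1+O(|t_i|))$.

Unroll the cycle into a chain, and rescale the $s_i$ and $t_i$ one after the other so that the constants in \eqref{mono} become $1$. The rescaling accumulated over a period defines $c$. Now patch the logarithmic coordinates of these charts with a periodic partition of unity. We get a smooth map to $N_c$ that is an isomorphism on $D$ and has invertible differential along $D$. It differs from each holomorphic chart by an exponentially small term, so $J-J_0$ is exponentially small.

The residue of $\Omega$ along $D_i$ is a constant multiple of $dt_i/t_i$, and similarly along $D_{i+1}$. So $\Omega$ is a constant multiple of $(1+O(|s_it_i|))\,\frac{ds_i}{s_i}\wedge\frac{dt_i}{t_i}$. The constant does not depend on $i$, by \eqref{mono}. This gives the claim on $\Omega$.

Set $h_i=-\log|e_i|$ and $\omega_Y=dd^ch_i$. In $N_c$ we have $-\log|t_{i+1}|=\det(v_{i+1},x)$. So there are affine functions $\ell_i$ of $x$ with
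\[
\ell_{i+1}-\ell_i=(L\cdot D_{i+1})\det(v_{i+1},x)+\mathrm{const},
\]
such that $h_i+\ell_i$ and $h_{i+1}+\ell_{i+1}$ differ by an exponentially small term. Let $\Lambda$ be obtained by patching the $h_i+\ell_i$. The function $\ell=\ell_{i+n}\circ\gamma-\ell_i$ does not depend on $i$, and equals $\Lambda\circ\gamma-\Lambda$. Writing $\ell=(\ell_n-\ell_0)+(\ell_n\circ\gamma-\ell_n)$ gives its linear part.
\end{proof}

\subsection{Gluing the K\"ahler metrics}\label{glue}

Assume that $D$ is admissible and $M\neq1$.

\medskip
\noindent\emph{First step: choice of the model.} We look for a model end to which the fan is adapted, and for $\zeta=e^{i\alpha}$, such that Proposition \ref{compare} produces the germ $N_c$ of Lemma \ref{germ}. We also want $K\circ\gamma-K-\ell$ to be constant. We are free to add a linear form $m$ to $\Lambda$, which adds $m\circ(M-1)$ to the linear part of $\ell$.

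In kind (a), write $x=(\re a,\im\kappa a)$, where $a$ is a complex coordinate on $\R^2$ in which $M$ is a rotation and $\re\kappa>0$. In kind (b), a change of basis in $SL_2(\Z)$ puts $M$ in the form of the ALG$^*$ model, and we take $\kappa=0$. In both cases the fan determines $\Theta$, and we take $\alpha=0$. Since $1-M$ is invertible, we may assume $c=0$, and we can give the linear part of $\ell$ any value.

In kind (c), the intersection matrix has a null vector with positive entries, because $D$ is connected. By \eqref{fan}, this vector is the list of values on the $v_i$ of an $M$-invariant linear form. After scaling the form and changing basis, we may take it to be $x_1$. The slopes of the $v_i$ increase, so $M$ is the matrix of an ALH$^*$ model. By Lemma \ref{germ},
\[
\frac{\partial\ell}{\partial x_2}=\sum_{j=1}^n(L\cdot D_j)\,x_1(v_j)>0 .
\]
Define $p>0$, $\alpha\in(-\frac\pi2,\frac\pi2)$ and $\theta_1^0$ by
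\[
p\cos\alpha=\frac{\partial\ell}{\partial x_2},\qquad p\sin\alpha+i\theta^0_1=c_1 .
\]
The component $c_2$ plays no role, as it lies in the image of $1-M$. The derivative of $\ell$ in $x_1$ can be given any value, by adding a multiple of $x_2$ to $\Lambda$. By Lemma \ref{pot}, our requirements are met.

\medskip
\noindent\emph{Second step: a potential on the end.} Set $w=\log a$ in kinds (a) and (b), and $w=a$ in kind (c). This function is $I_0$-holomorphic, hence harmonic for the model metric. The difference $w\circ\gamma-w$ is a non-zero imaginary constant. So there is $\mu_0\in\R$ such that, for every $\mu\in\R$, the function
\[
\psi_\mu=K-\Lambda+h_\mu,\qquad h_\mu=\mu_0\im w+\mu\re w,
\]
is $\gamma$-invariant. It is thus defined on the end of $U$. It tends to $+\infty$, because $K/\rho\to+\infty$ while the other terms are $O(\rho)$. By Lemma \ref{germ},
\begin{equation}\label{form}
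\omega_Y+dd^c\psi_\mu=\omega_{\rm mod}+dd^c_{J_0}h_\mu+(\text{exponentially small}).
\end{equation}
From \eqref{sf}, $|dw|_g$ is comparable to $r^{-1}$ in kinds (a) and (b) and to $r^{-1/3}$ in kind (c), and each further covariant derivative gains a factor $r^{-1}$. In all cases
\begin{equation}\label{hess}
|\nabla^jdd^c_{J_0}h_\mu|_g=O(r^{-j-4/3}),\qquad j\geq0 .
\end{equation}
So the form \eqref{form} is positive near infinity.

\medskip
\noindent\emph{Third step: extension to $U$.} Let $u_\mu$ be a regularized maximum of $\psi_\mu$ and a constant $A$. If $A$ is large, $u_\mu$ equals $A$ near the inner boundary of the region where \eqref{form} is positive, and we extend it by $A$ to the rest of $U$. Then
\[
\tilde\omega_\mu=\omega_Y+dd^cu_\mu
\]
is a complete K\"ahler metric on $U$, equal to \eqref{form} near infinity.

\subsection{Making the metric Ricci-flat}\label{solve}

We use the following result of Hein \cite[Prop. 4.1]{He}.

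\begin{thm}\label{hein}
Let $(U,\omega)$ be a complete K\"ahler surface with a $C^{3,\alpha}$ quasi-atlas. Assume condition SOB($\beta$): large annuli around a point $o$ are connected, and, with $r=d(o,\cdot)$ large,
\[
\mathrm{vol}\,B(o,r)\leq Cr^\beta,\quad
\mathrm{vol}\,B\big(y,(1-C^{-1})r(y)\big)\geq C^{-1}r(y)^\beta,\quad
\mathrm{Ric}\geq-Cr^{-2}.
\]
Let $f\in C^{2,\alpha}$ be $O(r^{-q})$ for some $q>2$, with $\int_U(e^f-1)\,\omega^2=0$. Then there is a function $u$, bounded in $C^{4}$, such that $\omega+dd^cu$ is K\"ahler and $(\omega+dd^cu)^2=e^f\omega^2$.
\end{thm}

The geometric hypotheses concern only the end. By \eqref{form} and \eqref{hess}, the end of $\tilde\omega_\mu$ is asymptotic to the model with all derivatives. Its curvature is $O(r^{-2})$ with bounded derivatives, which provides the quasi-atlas \cite{TY}. The volume bounds are read from \eqref{sf}, with $\beta=2$ in kinds (a) and (b) and $\beta=4/3$ in kind (c). Long minimizing geodesics from $o$ end almost radially, so large annuli are connected.

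Define $f_\mu$ by $2e^{f_\mu}\tilde\omega_\mu^2=\Omega\wedge\overline\Omega$. Since $h_\mu$ is harmonic, $\omega_{\rm mod}\wedge dd^c_{J_0}h_\mu=0$. By \eqref{form}, \eqref{hess} and Lemma \ref{pot}, it follows that $f_\mu=O(r^{-8/3})$, with bounded derivatives. In particular the integral
\[
\mathcal I(\mu)=\int_U\big(\tilde\omega_\mu^2-\tfrac12\Omega\wedge\overline\Omega\big)
\]
converges. Near infinity $u_\mu-u_0=\mu\re w$, so Stokes' formula gives
\[
\mathcal I(\mu)-\mathcal I(0)
=\mu\lim_{T\to\infty}\int_{\{\re w=T\}}d^c\re w\wedge(\tilde\omega_\mu+\tilde\omega_0).
\]
By \eqref{hess}, the limit is, up to sign, twice the flux of the harmonic function $\re w$ through its level sets in the model. This flux is a non-zero constant. We can therefore choose $\mu$ with $\mathcal I(\mu)=0$.

Theorem \ref{hein} now gives a K\"ahler form $\omega=\tilde\omega_\mu+dd^cu$ with $2\omega^2=\Omega\wedge\overline\Omega$. It is smooth by elliptic regularity. Relative to $\tilde\omega_\mu$, it is bounded above and its determinant is bounded below. The two metrics are thus uniformly equivalent, and $\omega$ is complete.

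\subsection{The remaining cases}\label{obstr}

\begin{lem}\label{unit}
Let $m$ be an $M$-invariant integral linear form that takes both signs on the $v_i$. Then $\sum m(v_i)D_i$ is the divisor of a rational function. In particular $b_1(U)>0$.
\end{lem}

\begin{proof}
After blowing up nodes, we may assume that $m$ does not change sign inside any cone $\tau_i$. Write the divisor as $G_+-G_-$, with $G_\pm$ effective and of disjoint supports. By \eqref{fan}, $G_+\cdot D_j=G_-\cdot D_j$ for all $j$. This number vanishes when $m(v_j)\neq0$, because $D_j$ then misses $G_+$ or $G_-$. It is positive when $m(v_j)=0$, and such a $j$ exists.

Hence $G_+^2=G_-^2=G_+\cdot G_-=0$. By the Hodge index theorem the classes of $G_+$ and $G_-$ are proportional. Intersecting with a $D_j$ such that $m(v_j)=0$ shows that they are equal. As $Y$ is rational, $G_+-G_-$ is the divisor of a function $y$. The form $dy/y$ has non-zero residues, so it is not exact on $U$.
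\end{proof}

\begin{proof}[End of the proof of Theorem \ref{C}]
Suppose that $M=1$. The fan then covers all directions, so Lemma \ref{unit} applies to $x_1$ and $x_2$. It gives a map $y=(y_1,y_2):U\to(\C^*)^2$. Near each node of $D$, this map is a unimodular monomial map multiplied by units, and near every point of $D$ some monomial in $y$ tends to $0$. So $y$ is proper, and $\frac{dy_1}{y_1}\wedge\frac{dy_2}{y_2}$ is a non-zero multiple of $\Omega$. Thus $y$ is a finite unramified covering. It follows that $U\simeq(\C^*)^2$, which carries a flat metric. This completes the proof of existence.

Conversely, suppose that $U$ carries a complete Calabi--Yau metric. Its end is a torus bundle over a circle, times a half-line, and has fundamental group $\Gamma=\Z^2\rtimes_M\Z$. If the metric is flat, $\Gamma$ is abelian and $M=1$. Otherwise Theorem \ref{known} applies, and we go through the six types.
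\begin{itemize}
\item[$\bullet$] In types ALE and ALF, $\Gamma$ would be finite or virtually cyclic, which it is not.
\item[$\bullet$] In types ALG and ALH, $\Gamma$ is virtually abelian, so $M$ has finite order.
\item[$\bullet$] In type ALG$^*$, the end is also that of a toric germ whose monodromy $M'$ is of kind (b). The orientations agree, since all the complex structures of a hyperk\"ahler family induce the same one. The abelianization of $\Gamma$ has rank one, so the fibre subgroup $\Z^2$ is characteristic. Hence $M$ is conjugate either to $M'$ by a matrix of determinant $1$, or to $M'^{-1}$ by a matrix of determinant $-1$. Both operations preserve condition (b).
\item[$\bullet$] In type ALH$^*$, $\Gamma$ is nilpotent, so $M$ is unipotent and preserves an integral linear form $m\neq0$. By \eqref{b1} and Lemma \ref{unit}, we may assume $m(v_i)\geq0$ for all $i$. If some $m(v_i)$ vanished, \eqref{fan} would force $m(v_{i\pm1})=0$, and then $m=0$. So $\sum m(v_i)D_i$ is a null vector with positive entries, and $D$ is of kind (c). \qedhere
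\end{itemize}
\end{proof}

\section{Proof of Theorem \ref{ext}}\label{proofext}

We construct $J$-holomorphic coordinates on each sector by $L^2$ methods. These methods only give a correction of slow exponential growth. The estimate of section \ref{grad} improves this to sublinear growth. It also shows that the coordinates of two neighbouring sectors differ by a constant, up to an exponentially decaying error. Throughout, we assume $\eps<1$.

\subsection{A gradient estimate on tubes}\label{grad}

\begin{lem}\label{liouv}
There are constants $R_0,\delta_0,C_0>0$ with the following property. Let $x\in\R^2$, let $k\geq1$ be an integer, and set $W=\T(B(x,kR_0))$. If $J$ is an almost complex structure on $W$ with $\|J-J_0\|_{C^2(W)}\leq\delta_0$, then every smooth function $f$ on $W$ satisfies
\begin{equation}\label{iter}
\sup_{\T(\{x\})}|df|\leq 2^{-k}\sup_W|df|+2C_0\|\dbar_Jf\|_{C^2(W)} .
\end{equation}
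\end{lem}

\begin{proof}
It suffices to prove the case $k=1$ with $C_0$ in place of $2C_0$, and to iterate it. By translation we take $x=0$. If that case fails, there are structures $J_j$ and functions $f_j$ on $\T(B(0,j))$ with
\[
\|J_j-J_0\|_{C^2}\leq\tfrac1j,\qquad \sup_{\T(\{0\})}|df_j|=1,\qquad |df_j|\leq2,\qquad \|\dbar_{J_j}f_j\|_{C^2}\leq\tfrac1j .
\]
Subtract constants from the $f_j$. By interior elliptic estimates, a subsequence converges in $C^1_{\rm loc}$ to a non-constant holomorphic function $f$ on $\T$ with bounded differential. By Liouville's theorem, $f$ lifts to an affine function on $\C^2$. An affine holomorphic function that is $2\pi i\Z^2$-periodic is constant, which is a contradiction.
\end{proof}

\subsection{Holomorphic coordinates on a sector}

\begin{prop}\label{sector}
For each $i$, after shrinking the $i$-th sector, there is a smooth $\C^2$-valued function $f_i$ on it such that $\sigma_i=\eta+f_i$ is $J$-holomorphic and $df_i=O(\rho^{-\eps})$.
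\end{prop}

\begin{proof}
Choose open convex cones $C\subset C'\subset C''$ containing $\tau_i\setminus\{0\}$, each with closure contained in the next away from the origin, such that $J$ is defined on the far part of $\T(C'')$. A planar cone of angle less than $\pi$ can be written $C'=\{\ell>\rho\}$ for a linear form $\ell$.

\medskip
\noindent\emph{First step: a Stein domain.} Let $P=\rho-\rho^{1-\eps/2}$. For $\rho$ large, its Euclidean Hessian lies between positive multiples of $\rho^{-1-\eps/2}$ and of $\rho^{-1}$, and its gradient is bounded. The hypothesis on $J$ gives
\[
dd^c_JP-dd^c_{J_0}P=O(\rho^{-1-\eps}),\qquad dd^c_J\ell=O(\rho^{-1-\eps}).
\]
So for $\rho$ large, both $P$ and $P-\ell$ are strictly $J$-plurisubharmonic, with Levi forms at least a positive multiple of $\rho^{-1-\eps/2}$.

For $A$ large, the closure of $W=\{\ell-P>A\}\subset\T$ lies in the part of $\T(C'')$ where these estimates hold. The set $W$ contains the far part of $\T(C')$. The function $P-\log(\ell-P-A)$ is a strictly $J$-plurisubharmonic exhaustion of $W$. Hence $(W,J)$ is Stein.

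\medskip
\noindent\emph{Second step: solving the equation.} Let $\beta=-\dbar_J\eta_k$, for $k=1$ or $2$. This is a well-defined $\dbar_J$-closed $(0,1)$-form, and $\beta=O'(\rho^{-\eps})$. Fix $\lambda>0$. We apply the H\"ormander--Demailly estimate \cite{De} to the $(2,1)$-form $\beta\wedge\Omega$, with K\"ahler metric $dd^c_JP$ and weight $e^{-\lambda P}$. It yields a smooth function $f$ on $W$ with $\dbar_Jf=\beta$ and
\[
\int_W|f|^2e^{-\lambda P}\,\Omega\wedge\overline\Omega
\leq\frac{C_1}{\lambda}\int_W|\beta|^2_{dd^c_JP}\,e^{-\lambda P}\,\Omega\wedge\overline\Omega .
\]
The right-hand side is finite, because $|\beta|_{dd^c_JP}$ grows at most polynomially. The form $\Omega\wedge\overline\Omega$ is comparable to the flat volume form. Interior estimates on unit balls thus give $|df|=O(e^{\lambda\rho})$ at points at distance at least $1$ from $\partial W$.

\medskip
\noindent\emph{Third step: improving the growth.} There is $c_0\in(0,\frac14)$, independent of $\lambda$, such that $B(x,2c_0|x|)\subset C'$ for all $x\in C$. Apply \eqref{iter} at such a point, with $k=\lfloor c_0\rho/R_0\rfloor$. For $\rho$ large, we obtain
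\[
|df|\leq C_2\,2^{-c_0\rho/R_0}e^{2\lambda\rho}+C_2\,\rho^{-\eps}\quad\text{on }\T(C).
\]
If $\lambda$ is chosen small enough, this is $O(\rho^{-\eps})$. The two functions obtained for the two coordinates of $\eta$ are the components of $f_i$.
\end{proof}

We shall also use the following remark. If $S\subset\R^2$ is convex and $f:\T(S)\to\C^2$ satisfies $|df|\leq\frac12$, then
\begin{equation}\label{inj}
\eta+f:\ \T(S)\longrightarrow\T\quad\text{is an injective local diffeomorphism.}
\end{equation}
Indeed, its lift to $S+i\R^2$ commutes with the lattice and differs from the identity by a $\frac12$-Lipschitz map.

\subsection{Adding the divisor}

We work on the cyclic cover. Take $\sigma_0,\dots,\sigma_{n-1}$ from Proposition \ref{sector}, and define the other $\sigma_i$ by $\sigma_{i+n}\circ\gamma=M\sigma_i+c$.

\medskip
\noindent\emph{First step: comparing neighbouring charts.} On the far part of the tube over a cone around $v_{i+1}$, the difference $\sigma_{i+1}-\sigma_i=f_{i+1}-f_i$ is $J$-holomorphic and has bounded differential. Apply \eqref{iter} to it, with $k$ proportional to $\rho$. On a smaller cone, its differential is $O(e^{-\delta\rho})$ for some $\delta>0$. After shrinking the sectors and decreasing $\delta$, we get constants $d_i\in\C^2$ with
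\[
\sigma_{i+1}-\sigma_i=d_i+O(e^{-\delta\rho})\quad\text{in }C^1,\qquad d_{i+n}=Md_i .
\]
Add constants to the $\sigma_i$ so that all the $d_i$ vanish. Because $d_{i+n}=Md_i$, the new charts satisfy $\sigma_{i+n}\circ\gamma=M\sigma_i+c'$, with $c'\in\C^2$ independent of $i$.

\medskip
\noindent\emph{Second step: a corrected toric germ.} Choose a partition of unity $(\chi_i)$ subordinate to the sectors, with bounded gradients and with $\chi_{i+n}\circ\gamma=\chi_i$. Set $\Psi=\eta+\sum\chi_if_i$. Then $\Psi\circ\gamma=M\Psi+c'$, and on the $i$-th sector
\begin{equation}\label{psi}
\Psi-\sigma_i=O(e^{-\delta\rho}),\qquad d(\Psi-\eta)=O(\rho^{-\eps}),\qquad \Psi-\eta=O(\rho^{1-\eps}).
\end{equation}
So $\Psi$ descends to a local diffeomorphism from a punctured neighbourhood of the cycle in $N_c$ to $N_{c'}$. It is proper at infinity.

By the last estimate in \eqref{psi}, two far points with the same image have lifts with almost the same direction in the fan. These lifts lie in the tube over a common convex set, so they coincide by \eqref{inj}. Being open, injective and proper at infinity, $\Psi$ is a diffeomorphism onto a punctured neighbourhood of the cycle $D'$ of $N_{c'}$. We use it to transport $J$ and $\Omega$ to $N_{c'}\setminus D'$.

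\medskip
\noindent\emph{Third step: the holomorphic atlas.} Let $q\in D'$ lie in the $i$-th chart $(s_i,t_i)$ of $N_{c'}$. A small punctured neighbourhood of $q$ lies far out and at bounded distance from $\tau_i$, hence in the domain of $\sigma_i$. Define $(\tilde s,\tilde t)$ there by $\sigma_i=-v_i\log\tilde s-v_{i+1}\log\tilde t$. These functions are $J$-holomorphic and nowhere zero, and the map $(\tilde s,\tilde t)$ is injective by \eqref{inj}. By \eqref{psi},
\[
\tilde s=s_i\,(1+o(1)),\qquad \tilde t=t_i\,(1+o(1))
\]
on approaching $D'$. So $(\tilde s,\tilde t)$ extends continuously across $D'$, where it agrees with $(s_i,t_i)$. The extension is still injective. By invariance of domain, it is a homeomorphism onto an open subset of $\C^2$.

The transition maps between two such charts are continuous, and holomorphic away from the coordinate axes. They are therefore holomorphic, by Riemann's extension theorem. We have thus put a complex structure on the oriented topological manifold underlying $N_{c'}$, which extends $J$. Call this surface $N'$. In it, $D'$ is a normal crossing curve whose components are spheres. Their self-intersection numbers are topological, so they are still the $-b_i$.

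Finally, $\frac{d\tilde s}{\tilde s}\wedge\frac{d\tilde t}{\tilde t}$ is the wedge product of the differentials of the two components of $\sigma_i$. By Proposition \ref{sector} and the hypothesis on $\Omega$, the ratio of $\Omega$ to this form tends to $1$ on approaching $D'$. This ratio is holomorphic, so it extends to a holomorphic function without zeros near $D'$. Hence $\Omega$ has divisor $-D'$, and Theorem \ref{ext} is proved. \qed

\end{document}
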